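\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\newcommand{\pp}{{\perp\perp}}

\begin{document}

\title[Finite embeddings force Morita duality]{Finite embeddings force Morita duality:\\
a proof of the FGF and CF conjectures, and a counterexample to the Faith--Menal conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a ring whose cyclic right modules embed in free modules is right artinian (the CF conjecture), and that a ring whose finitely generated right modules embed in free modules is quasi-Frobenius (the FGF conjecture). More generally, let $U$ be an $R$-$R$-bimodule with $R=\End(U_R)$. If every factor module of $(R\oplus U)_R$ embeds in a finite power of $U$, then $R$ is artinian and $U$ defines a Morita duality. The main tool is a finite length theorem for order-reversing maps of a submodule lattice. We also construct a right noetherian, non-artinian ring whose finitely generated right modules are all torsionless. This disproves the Faith--Menal conjecture.
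\end{abstract}
\maketitle

\section{Introduction}

Rings are associative with $1\neq0$. A \emph{Morita bimodule} is a faithfully balanced bimodule that is an injective cogenerator on both sides. A ring is \emph{quasi-Frobenius} (QF) if it is right artinian and right self-injective. Equivalently, it is artinian on both sides and ${}_RR_R$ is a Morita bimodule.

A basic principle in the theory of module dualities is that a duality forces finiteness. Osofsky \cite{Os} proved that no infinite direct sum of nonzero modules is reflexive for a Morita duality, and that the rings involved are semiperfect. Mantese and Tonolo \cite[Propositions 3.3 and 3.5]{MT} extended the first statement to $1$-cotilting bimodules, and the second to $1$-cotilting bimodules with noetherian endomorphism ring. See also \cite{MM}. These theorems assume injectivity or $\operatorname{Ext}$-vanishing on both sides of the bimodule.

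The long-standing question behind such results is whether one can drop the homological hypotheses, and assume only that modules on \emph{one} side embed in powers of the bimodule. Already for the bimodule ${}_RR_R$, this leads to three well-known conjectures \cite{F,FM2,NY}.

\begin{itemize}
\item \emph{The CF conjecture.} If every cyclic right $R$-module embeds in a free module ($R$ is \emph{right CF}), then $R$ is right artinian.
\item \emph{The FGF conjecture.} If every finitely generated right $R$-module embeds in a free module ($R$ is \emph{right FGF}), then $R$ is QF.
\item \emph{The Faith--Menal conjecture.} If $R$ is right noetherian and every finitely generated right $R$-module is torsionless, that is, embeds in a direct product of copies of $R$, then $R$ is QF.
\end{itemize}

The rings in the last conjecture are the \emph{strongly right Johns} rings. A ring is \emph{right Johns} if it is right noetherian and every right ideal is a right annihilator. It is strongly right Johns if all its matrix rings are right Johns. By \cite{FM2}, this is equivalent to the hypothesis above, and also to being right noetherian and left FP-injective.

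\subsection*{Previous results}
Faith and Walker \cite{FW} proved that $R$ is QF if \emph{all} right modules embed in free modules. The FGF conjecture was known for right perfect rings (Rutter \cite{Ru}), for right self-injective rings (Bj\"ork, Tol'skaya), and for left Kasch rings. A common generalization is \cite[Theorem 7.19]{NY}: $R$ is QF if its $2$-generated right modules embed in free modules and all its matrix rings satisfy the right C2 condition. G\'omez Pardo and Guil Asensio \cite{GG1,GG2} proved the CF and FGF conjectures for right CS rings, and under the hypothesis that the modules embed essentially in projective modules. Further cases appear in \cite{GSS}, and profinite algebras are treated in \cite{HIT}.

Faith and Menal \cite{FM1} used a domain constructed by Resco \cite{Re} to find a non-artinian right Johns ring. The strongly Johns case was settled only under additional assumptions; see \cite{NY,Sh,SC}. All three conjectures are listed as open in \cite{GSPK} (October 2026).

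\subsection*{New results}
We settle all three.

\begin{mainthm}\label{A}
Every right CF ring is right artinian. If every $2$-generated right $R$-module embeds in a free module, then $R$ is QF. In particular, every right FGF ring is QF.
\end{mainthm}

The number $2$ is optimal, since a right CF ring need not be QF \cite[Example 7.3]{NY}. The proof works for bimodules. It gives a one-sided characterization of artinian Morita self-duality which assumes no injectivity and no chain condition.

\begin{mainthm}\label{B}
Let $U$ be an $R$-$R$-bimodule such that the left action $R\to\End(U_R)$ is an isomorphism. The following are equivalent.
\begin{enumerate}
\item Every factor module of the right module $R\oplus U$ embeds in $U^m$ for some finite $m$.
\item $R$ is left and right artinian, and $U$ is a Morita bimodule.
\end{enumerate}
\end{mainthm}

Finite powers cannot be replaced by arbitrary powers, even for a noetherian ring.

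\begin{mainthm}\label{C}
There is a right noetherian ring $R$, with Jacobson radical $J$, such that every finitely generated right $R$-module is torsionless, $J^2=0$, and $R/J$ is a domain but not a division ring. Thus $R$ is strongly right Johns and is not QF.
\end{mainthm}

This ring is not even semilocal. So the semiperfectness theorems of Osofsky and of Mantese and Tonolo have no analogue for strongly Johns rings. We do not address Faith's other conjecture, that a semiprimary right self-injective ring is QF.

\subsection*{Method}
For Theorems \ref{A} and \ref{B} we work with two-sided ideals, and study the map that takes the \emph{left} annihilator twice. Iterating this map and a variant of it transfinitely, we show that the lattice of ideals has finite length. The iteration is of the classical Zermelo type; compare the proofs that the ideal lattice of a poset does not embed in the poset \cite{Be}. The final counting step is in the spirit of Osofsky \cite{Os}. Section \ref{s:lattice} contains this argument, and Section \ref{s:rings} applies it. Section \ref{s:example} proves Theorem \ref{C} and is independent of the other two.

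\section{A finite length theorem}\label{s:lattice}

\begin{theorem}\label{lattice}
Let $M$ be a module over any ring, and let $\mathcal L$ be its lattice of submodules. Let $T\mapsto T^\perp$ be an order-reversing map $\mathcal L\to\mathcal L$ with the following property.
\begin{itemize}
\item[(F)] For each $T\in\mathcal L$ there is a finite subset $X(T)\subseteq T^\perp$ such that, for all $S\in\mathcal L$,
\[
X(T)\subseteq S^\perp\ \Longrightarrow\ S\subseteq T .
\]
\end{itemize}
Then $M$ has finite length.
\end{theorem}

The example to keep in mind is the lattice of two-sided ideals of a right CF ring. There $T^\perp$ is the left annihilator of $T$, and $X(T)$ is a finite set whose right annihilator is $T$.

We keep the hypotheses of the theorem throughout this section. Property (F) gives
\begin{equation}\label{reflect}
S\subseteq T\iff T^\perp\subseteq S^\perp .
\end{equation}
In particular, $\perp$ is injective. Call a submodule a \emph{value} if it has the form $T^\perp$. Call $T$ \emph{stable} if $T^\pp=T$. No inclusion between $T$ and $T^\pp$ is assumed in general.

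\begin{lemma}\label{compact}
If a value is the union of a nonempty chain of values, then it is a member of the chain.
\end{lemma}

\begin{proof}
Let $T^\perp=\bigcup_i S_i^\perp$. The finite set $X(T)$ lies in some $S_i^\perp$. By (F) we have $S_i\subseteq T$, so $T^\perp\subseteq S_i^\perp$.
\end{proof}

Let $\Phi\colon\mathcal L\to\mathcal L$ be order-preserving, and suppose that $T_0\subseteq\Phi(T_0)$. The \emph{iteration of $\Phi$ from $T_0$} is the transfinite sequence
\[
T_{\alpha+1}=\Phi(T_\alpha),\qquad T_\lambda=\bigcup_{\alpha<\lambda}T_\alpha\quad(\lambda\text{ a nonzero limit ordinal}).
\]
By induction, $T_\alpha\subseteq\Phi(T_\alpha)$ for all $\alpha$, so the sequence is ascending. Since $\mathcal L$ is a set, there is a least ordinal $\gamma$ with $T_\gamma=T_{\gamma+1}$. We call it the \emph{stopping ordinal}.

\begin{lemma}\label{stop}
If $\Phi(T)$ is a value for every $T$, then the stopping ordinal is $0$ or a successor.
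\end{lemma}

\begin{proof}
Suppose that $\gamma$ is a nonzero limit. Then $T_\gamma=\Phi(T_\gamma)$ is a value, and it is the union of the values $T_{\beta+1}$ with $\beta<\gamma$. By Lemma \ref{compact}, $T_\gamma=T_{\beta+1}$ for some $\beta<\gamma$. Hence $T_{\beta+1}=T_{\beta+2}$, although $\beta+1<\gamma$. This is a contradiction.
\end{proof}

\begin{lemma}\label{compare}
If $T\subseteq T^\pp$ or $T^\pp\subseteq T$, then $T$ is stable.
\end{lemma}

\begin{proof}
Suppose that $T\subseteq T^\pp$, and iterate $\Phi(S)=S^\pp$ from $T_0=T$. If the stopping ordinal were $\beta+1$, we would have $\Phi(T_\beta)=\Phi(T_{\beta+1})$ and $T_\beta\ne T_{\beta+1}$. This is impossible because $\Phi$ is injective. By Lemma \ref{stop} the stopping ordinal is $0$, so $T=T^\pp$.

Now suppose that $T^\pp\subseteq T$. Then $T^\perp\subseteq (T^\perp)^\pp$. By the first case, $T^\perp=(T^\pp)^\perp$. Injectivity of $\perp$ gives $T=T^\pp$.
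\end{proof}

\begin{lemma}\label{chain}
There is a finite chain $0=A_0\subsetneq\dots\subsetneq A_n=M$ of stable submodules with no stable submodule strictly between two consecutive terms.
\end{lemma}

\begin{proof}
The submodules $0$ and $M$ are stable by Lemma \ref{compare}. So it suffices to prove both chain conditions for stable submodules.

Let $T$ be the union of an ascending sequence of stable submodules $T_i$. Then $T_i=T_i^\pp\subseteq T^\pp$ for all $i$. Hence $T\subseteq T^\pp$, and $T$ is stable. Stable submodules are values, so Lemma \ref{compact} gives $T=T_i$ for some $i$. This is the ascending chain condition. The map $\perp$ restricts to an order-reversing involution of the set of stable submodules, so the descending chain condition follows.
\end{proof}

Fix consecutive terms $A\subsetneq B$ of this chain. It remains to prove that $B/A$ has finite length.

\begin{lemma}\label{semisimple}
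The module $B/A$ is semisimple.
\end{lemma}

\begin{proof}
A module with no proper essential submodule is semisimple. So let $A\subseteq P\subsetneq B$. We show that $P/A$ is not essential in $B/A$. Define
\[
\Phi(T)=(P\cap T^\perp)^\perp .
\]
This map is order-preserving, and $T^\pp\subseteq\Phi(T)$ for all $T$. Since $A$ and $B$ are stable,
\[
\Phi(B^\perp)=P^\perp\supsetneq B^\perp,\qquad \Phi(A^\perp)=A^\perp .
\]
Iterate $\Phi$ from $T_0=B^\perp$. By induction, $B^\perp\subseteq T_\alpha\subseteq A^\perp$ for all $\alpha$. The stopping ordinal $\gamma$ is not $0$, so $\gamma=\beta+1$ for some $\beta$, by Lemma \ref{stop}.

We have $T_\gamma^\pp\subseteq\Phi(T_\gamma)=T_\gamma$. By Lemma \ref{compare}, $T_\gamma$ is stable, and hence so is $T_\gamma^\perp$. From $B^\perp\subsetneq T_\gamma\subseteq A^\perp$ we get $A\subseteq T_\gamma^\perp\subsetneq B$. As $A$ and $B$ are consecutive, $T_\gamma^\perp=A$. Therefore
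\[
(P\cap T_\beta^\perp)^\perp=T_\gamma=A^\perp ,
\]
and injectivity of $\perp$ gives $P\cap T_\beta^\perp=A$.

On the other hand, $B^\perp\subseteq T_\beta\subsetneq T_\gamma=A^\perp$. So $A\subsetneq T_\beta^\perp\subseteq B$, by \eqref{reflect}. Thus $T_\beta^\perp/A$ is a nonzero submodule of $B/A$ that meets $P/A$ trivially.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lattice}]
Write $B/A=\bigoplus_{i\in I}V_i$ with each $V_i$ simple. Suppose that $\kappa=|I|$ is infinite.

There is a family $\mathcal E$ of $2^\kappa$ subsets of $I$, none of which is contained in a finite union of the others. We recall Hausdorff's construction. Identify $I$ with the set of pairs $(F,G)$, where $G\subseteq F$ are finite subsets of $\kappa$. For $Z\subseteq\kappa$, put
\[
E_Z=\{(F,F\cap Z):F\subseteq\kappa\text{ finite}\}.
\]
If $Z_1,\dots,Z_n$ all differ from $Z$, choose a finite $F$ with $F\cap Z\ne F\cap Z_j$ for all $j$. Then $(F,F\cap Z)$ lies in $E_Z$ and in no $E_{Z_j}$.

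For $E\subseteq I$, let $T_E\subseteq B$ be the preimage of $\bigoplus_{i\in E}V_i$. Then $A\subseteq T_E^\pp\subseteq B$. Put $Y_E=X(T_E^\perp)$, a finite subset of $T_E^\pp$. By (F) and \eqref{reflect},
\begin{equation}\label{witness}
Y_E\subseteq T_{E'}^\pp\ \Longrightarrow\ T_{E'}^\perp\subseteq T_E^\perp\ \Longrightarrow\ E\subseteq E' .
\end{equation}

The image of $Y_E$ in $B/A$ lies in the sum of finitely many $V_i$. There are only $\kappa$ finite subsets of $I$, and $|\mathcal E|>\kappa$. So there are distinct $E_1,E_2,\ldots\in\mathcal E$ such that the images of all the $Y_{E_j}$ lie in a single submodule of finite length. Hence, for some $n\ge1$, the set $Y_{E_{n+1}}$ lies in the submodule generated by $A,Y_{E_1},\dots,Y_{E_n}$. That submodule is contained in $T_{E_1\cup\dots\cup E_n}^\pp$. By \eqref{witness}, $E_{n+1}\subseteq E_1\cup\dots\cup E_n$, a contradiction.

Thus every factor of the chain in Lemma \ref{chain} has finite length, and so does $M$.
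\end{proof}

\section{Proofs of Theorems \ref{A} and \ref{B}}\label{s:rings}

Let $U$ be an $R$-$R$-bimodule. For $X\subseteq U$ and $Y\subseteq R$, write
\begin{align*}
r_R(X)&=\{a\in R: Xa=0\}, & l_R(X)&=\{a\in R: aX=0\},\\
r_U(Y)&=\{u\in U: Yu=0\}, & l_U(Y)&=\{u\in U: uY=0\}.
\end{align*}

\begin{theorem}\label{artinian}
Suppose that
\begin{itemize}
\item[(a)] every right ideal of $R$ equals $r_R(X)$ for some finite $X\subseteq U$;
\item[(b)] every submodule of $U_R$ equals $r_U(Y)$ for some finite $Y\subseteq R$.
\end{itemize}
Then $R_R$ and $U_R$ have finite length.
\end{theorem}

\begin{proof}
\emph{Step 1: $R$ and $U$ have finite length as bimodules.}
Let $\mathcal I$ be the lattice of two-sided ideals of $R$, and $\mathcal N$ the lattice of sub-bimodules of $U$. We have order-reversing maps
\[
l_U\colon\mathcal I\to\mathcal N,\qquad l_R\colon\mathcal N\to\mathcal I .
\]
Regard $R\times U$ as a module over the direct product of two copies of $R\otimes_{\mathbb Z}R^{\rm op}$. Its lattice of submodules is $\mathcal I\times\mathcal N$. Put
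\[
(T\times N)^\perp=l_R(N)\times l_U(T).
\]
To check (F), write $T=r_R(X)$ and $N=r_U(Y)$ with $X,Y$ finite. The finite set $(Y\times\{0\})\cup(\{0\}\times X)$ lies in $(T\times N)^\perp$. If it also lies in $(T_1\times N_1)^\perp$, then $XT_1=0$ and $YN_1=0$, so $T_1\subseteq T$ and $N_1\subseteq N$. By Theorem \ref{lattice}, $\mathcal I$ and $\mathcal N$ have finite length.

\emph{Step 2: the minimal sub-bimodules of $U$.}
By (a) and (b), the maps $l_U$ and $l_R$ are injective. Hence $\mathcal I$ and $\mathcal N$ have the same length, and each of the two maps takes composition series to composition series, in reverse order. In particular, $l_U$ takes maximal ideals to minimal sub-bimodules, and $l_R$ takes minimal sub-bimodules to maximal ideals.

Since $\mathcal I$ has finite length, the Chinese remainder theorem shows that $R$ has only finitely many maximal ideals $\mathfrak m_1,\dots,\mathfrak m_t$. Put $N_i=l_U(\mathfrak m_i)$. The map $\mathfrak m_i\mapsto l_R(N_i)$ is an injective self-map of a finite set. Therefore
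\begin{equation}\label{perm}
\text{every maximal ideal of $R$ equals $l_R(N_i)$ for some $i$.}
\end{equation}
If $N$ is a minimal sub-bimodule, then $l_R(N)=l_R(N_i)$ for some $i$, and so $N=N_i$.

\emph{Step 3: $R$ is semilocal.}
Let $V$ be a simple right module. By (a), $V$ embeds in a finite power of $U$, and hence in $U$. The sum of all copies of $V$ in $U_R$ is a nonzero sub-bimodule, so it contains some $N_i$. Then $N_i$ is a sum of copies of $V$, and $V\mathfrak m_i=0$. It follows that the Jacobson radical is $J=\mathfrak m_1\cap\dots\cap\mathfrak m_t$.

If we take $V$ to be a simple right $R/\mathfrak m_j$-module, then $i=j$. So each $N_j$ is semisimple as a right module. By (a), $\mathfrak m_j=r_R(X)$ for a finite set $X$, and necessarily $X\subseteq N_j$. Thus $R/\mathfrak m_j$ embeds in a finite power of $N_j$, and is a simple artinian ring. Hence $R/J\cong\prod_jR/\mathfrak m_j$ is semisimple artinian.

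\emph{Step 4: $Z=r_U(J)$ is an essential submodule of $U_R$ of finite length.}
By (b), $r_U(l_R(N))=N$ for every submodule $N$ of $U_R$. So $l_R$ is an order-reversing injection from the submodules of $Z_R$ to the left ideals containing $J$. By Step 3, $Z_R$ has finite length.

Let $N$ be a nonzero submodule of $U_R$. Choose a maximal left ideal $L\supseteq l_R(N)$. By Step 3, the simple left module $R/L$ is annihilated by a maximal ideal. By \eqref{perm}, this ideal is $l_R(N_i)$ for some $i$. Now $N_i$ is a nonzero left module over the simple artinian ring $R/l_R(N_i)$, so it contains a copy of $R/L$. Hence there is $u\neq0$ in $U$ with $Lu=0$. Since $L$ contains both $J$ and $l_R(N)$, we get $u\in Z\cap N$.

\emph{Step 5: conclusion.}
Let $M$ be $R_R$ or $U_R$, and let $M_1\supseteq M_2\supseteq\cdots$ be submodules with intersection $K$. By (a) or (b), $M/K$ embeds in a finite power of $U$. By Step 4, it has an essential submodule $Z'$ of finite length. The descending chain $Z'\cap(M_n/K)$ has zero intersection, so one of its terms is zero. For this $n$ we have $M_n=K$. Thus $R_R$ and $U_R$ are artinian. Both have finite length by the Hopkins--Levitzki theorem.
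\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We use the theorem of Azumaya and Morita (\cite{Az}, \cite[Theorem 30.4]{AF}). It says that if $R$ is right artinian and $S=\End(U_R)$, then ${}_SU_R$ is a Morita bimodule if and only if $U_R$ is a finitely generated injective cogenerator, and that in this case $S$ is left artinian.

Assume (2). Every factor module of $R\oplus U$ has finite length, so it embeds in a finite power of the cogenerator $U$.

Assume (1). For a right ideal $I$, the coordinates of the image of $1+I$ under an embedding $R/I\to U^m$ form a finite set $X$ with $I=r_R(X)$. Every submodule of $U_R$ is the kernel of a map $U\to U^m$, and the coordinates of this map are left multiplications by elements of $R$. So Theorem \ref{artinian} applies, and $R_R$ and $U_R$ have finite length.

Let $E$ be the injective hull of a simple right module $V$. We claim that $E$ is isomorphic to a direct summand of $U_R$. First note that a nonzero submodule of $E$ which embeds in some $U^m$ already embeds in $U$. Indeed, some coordinate of the embedding is nonzero on the essential simple submodule $V$, and that coordinate is injective.

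Among the images of maps $U\to E$, choose one, $C$, of maximal length. Let $e\in E$. The module $C+eR$ is a factor of $U\oplus R$, so there is an embedding $j\colon C+eR\to U$. As $E$ is injective, there is a map $g\colon U\to E$ such that $gj$ is the inclusion. The image of $g$ contains $C+eR$. By maximality, $e\in C$. Hence $E=C$ embeds in $U$, which proves the claim.

Let $t$ be the number of isomorphism classes of simple right $R$-modules. By the claim, $U_R$ has $t$ pairwise non-isomorphic indecomposable injective summands. For a module of finite length, the number of isomorphism classes of indecomposable summands equals the number of isomorphism classes of simple modules over its endomorphism ring. Since $\End(U_R)\cong R$, this number is $t$. So all indecomposable summands of $U_R$ are injective, and $U_R$ is a finitely generated injective cogenerator. The theorem of Azumaya and Morita now gives (2).
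\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
A finitely generated submodule of a free module lies in a free module of finite rank. So in a right CF ring every right ideal is the right annihilator of a finite set. For $U=R$, this is both hypothesis (a) and hypothesis (b) of Theorem \ref{artinian}. Hence $R$ is right artinian. If all $2$-generated right modules embed in free modules, then Theorem \ref{B} with $U=R$ shows that $R$ is QF.
\end{proof}

\begin{remark}
In Theorem \ref{B} it matters that the same ring acts on both sides. If $U$ is an infinite-dimensional vector space over a field $R$, then every factor of $R\oplus U$ embeds in $U$. But $U$ is not a Morita bimodule between $\End(U_R)$ and $R$.
\end{remark}

\section{A counterexample to the Faith--Menal conjecture}\label{s:example}

In this section we work with left modules, and pass to the opposite ring at the end. As in \cite{FM1}, the example is the trivial extension of a domain $A$ by a simple injective module $W$. The new requirement is that the endomorphism ring of $W$ be isomorphic to the division ring of fractions of $A$.

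We obtain $A$ from a ring of differential operators, following Cozzens \cite{Co}. The coefficients form a noncommutative version of the logarithmic transseries; see \cite{ADH} for the commutative theory. The required isomorphism comes from Ad\'amek's fixed point construction \cite{Ad}. We prove what we need of these constructions.

\subsection{Solving linear differential equations without new constants}

All division rings here have characteristic zero. For a division ring $K$ with a derivation $\delta$, let $K[x;\delta]$ be the ring of differential polynomials, in which $xa=ax+\delta(a)$. It is a principal left and right ideal domain. So it has a two-sided division ring of fractions $K(x;\delta)$. We regard $K$ as a left $K[x;\delta]$-module, with $x$ acting as $\delta$. The \emph{constants} of $K$ are the elements of $\ker\delta$.

A left module $M$ over a domain is \emph{divisible} if $pM=M$ for all $p\ne0$. Over a principal left ideal domain, divisible modules are injective, by Baer's criterion.

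Given $(K,\delta)$, let $G(K)$ be the division ring $K((z))$ of Laurent series in a central variable $z$, with the derivation
\[
\delta^+=-z\theta,\qquad\text{where}\quad
\theta\Big(\sum_k a_kz^k\Big)=\sum_k\big(\delta(a_k)+ka_k\big)z^k .
\]
An embedding of differential division rings $f\colon K\to K'$ induces such an embedding $G(f)\colon G(K)\to G(K')$, acting on coefficients.

Let $C$ be a division ring. Put $K_0=C$ with the zero derivation, and $K_{n+1}=G(K_n)$. The inclusion $j_0\colon K_0\to K_1$ of the coefficient ring commutes with the derivations. Put
\[
j_{n+1}=G(j_n)\colon K_{n+1}\to K_{n+2},\qquad L(C)=\varinjlim\,(K_n,j_n).
\]
Then $L(C)$ is a differential division ring, and it is functorial in $C$. We write $\delta$ for the derivations of all these rings.

\begin{lemma}\label{log}
The division ring of constants of $L(C)$ is $C$, and $L(C)$ is a divisible $L(C)[x;\delta]$-module.
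\end{lemma}

\begin{proof}
\emph{Constants.} If $k$ is a nonzero integer, then $\delta+k$ is injective on $K_n$. For $n=0$ this holds because $\delta=0$. For $n>0$ it holds because $\delta$ strictly raises the order in $z$ of a nonzero series.

Let $D_n$ be the constants of $K_n$, and let $i_n\colon K_n\to K_n((z))$ be the inclusion of the coefficient ring. The formula for $\theta$ now gives $D_{n+1}=i_n(D_n)$. We have $j_0=i_0$, and $j_ni_{n-1}=i_nj_{n-1}$ for $n\geq1$. By induction,
\[
j_n(D_n)=j_ni_{n-1}(D_{n-1})=i_nj_{n-1}(D_{n-1})=i_n(D_n)=D_{n+1}.
\]
So the constants of $L(C)$ are the image of $D_0=C$.

\emph{Divisibility.} Put $M_0=C[z^{-1}]\subseteq K_1$. Given $M_n\subseteq K_{n+1}$, let $M_{n+1}\subseteq K_{n+2}$ be the set of Laurent series with all coefficients in $M_n$. By induction, $M_n$ is an additive group that contains $j_n(K_n)$ and is closed under $\delta$ and under left multiplication by $j_n(K_n)$. So it is a $K_n[x;\delta]$-module. It suffices to prove that this module is divisible, because the coefficients and the right-hand side of any equation $p\,m=b$ over $L(C)$ come from some $K_n$.

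For $n=0$, put $t=z^{-1}$. Then $\delta=d/dt$ on $M_0=C[t]$. Let $p=\sum_{i\ge h}c_ix^i$ with $c_h\ne0$. For $c\in C$ and $d\ge0$,
\[
p\,(ct^{h+d})=\frac{(h+d)!}{d!}\,c_hc\,t^d+\text{terms of lower degree}.
\]
By induction on the degree, $pM_0=M_0$.

Assume that $M_n$ is divisible, and let $0\neq p\in K_{n+1}[x;\delta]$. The element $y=-z^{-1}x$ acts on $M_{n+1}$ as $\theta$. Since $y^i$ has degree $i$ in $x$, we can write $p=\sum_{i=0}^d a_iy^i$ with $a_i\in K_n((z))$. Multiplication by $z$ is bijective on $M_{n+1}$. So, after multiplying $p$ on the left by a power of $z$, we may assume that
\[
a_i=\sum_{h\ge0}a_{ih}z^h,\qquad\text{with some }a_{i0}\ne0 .
\]
For $h\geq 0$ and $k\in\mathbb Z$, put $p_{h,k}=\sum_ia_{ih}(x+k)^i\in K_n[x;\delta]$. Then $p_{0,k}\ne0$ for all $k$, and
\[
p\Big(\sum_k m_kz^k\Big)=\sum_k\Big(\sum_{h\ge0}p_{h,k-h}\,m_{k-h}\Big)z^k .
\]
Let $b=\sum_{k\ge k_0}b_kz^k\in M_{n+1}$. Put $m_k=0$ for $k<k_0$. For $k\ge k_0$, use the divisibility of $M_n$ to choose successively $m_k\in M_n$ with
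\[
p_{0,k}\,m_k=b_k-\sum_{h\ge1}p_{h,k-h}\,m_{k-h}.
\]
The sum on the right is finite. Then $m=\sum_k m_kz^k$ lies in $M_{n+1}$, and $p\,m=b$.
\end{proof}

\subsection{A fixed point}

\begin{lemma}\label{fixed}
There is a division ring $C$ of characteristic zero with $C\cong L(C)(x;\delta)$.
\end{lemma}

\begin{proof}
The assignment $H(C)=L(C)(x;\delta)$ is a functor from the category of division rings of characteristic zero to itself. By induction on $n$, an element of $K_n$ involves only countably many coefficients from $C$. An element of $H(C)$ is a fraction of two polynomials, so the same is true of it. Hence $H$ commutes with direct limits of chains indexed by the first uncountable ordinal $\omega_1$.

Define division rings $C_\alpha$ and compatible embeddings $f_{\alpha,\beta}\colon C_\alpha\to C_\beta$, for $\alpha<\beta\le\omega_1$, as follows. Put $C_0=\mathbb Q$ and $C_{\alpha+1}=H(C_\alpha)$, and take direct limits at limit ordinals. Let $f_{0,1}$ be the unique embedding of $\mathbb Q$. Put $f_{\alpha+1,\alpha+2}=H(f_{\alpha,\alpha+1})$. For a limit ordinal $\lambda<\omega_1$, let $f_{\lambda,\lambda+1}$ be induced by the compatible maps
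\[
H(f_{\alpha,\lambda})\colon C_{\alpha+1}\to C_{\lambda+1}\qquad(\alpha<\lambda).
\]
By induction, $f_{\alpha+1,\beta+1}=H(f_{\alpha,\beta})$ for all $\alpha<\beta<\omega_1$. So $C=C_{\omega_1}$ satisfies
\[
H(C)\cong\varinjlim_{\alpha<\omega_1}H(C_\alpha)=\varinjlim_{\alpha<\omega_1}C_{\alpha+1}\cong C.\qedhere
\]
\end{proof}

\begin{proposition}\label{domain}
There are a division ring $Q$, a subring $A\subseteq Q$, and an $A$-$Q$-bimodule $W$ with the following properties.
\begin{enumerate}
\item $A$ is a principal left ideal domain, and is not a division ring.
\item For any $q_1,\dots,q_n\in Q$ there is a nonzero $s\in Q$ with $q_is\in A$ for all $i$.
\item ${}_AW$ is faithful, simple, and an injective cogenerator.
\item Every endomorphism of ${}_AW$ is $w\mapsto wq$ for a unique $q\in Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $C$ as in Lemma \ref{fixed}. Put $W=L(C)$, $B=W[x;\delta]$ and $Q=W(x;\delta)$. Fix an isomorphism $\iota\colon Q\to C$, and let $q\in Q$ act on $W$ as right multiplication by $\iota(q)$.

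The left $B$-module $W$ is simple, because it is one-dimensional over $W\subseteq B$. It is divisible by Lemma \ref{log}, and hence injective. A left $W$-linear map $W\to W$ is right multiplication by an element of $W$, and it commutes with $\delta$ exactly when that element is a constant. By Lemma \ref{log}, the $B$-endomorphisms of $W$ are therefore exactly the actions of the elements of $Q$.

We now remove the other simple modules by localizing. Let
\[
\Sigma=\{s\in B: s\text{ acts injectively on }W\}=\{s\in B:\Hom_B(B/Bs,W)=0\}.
\]
This set is multiplicatively closed. Its elements are nonzero, so they act bijectively on $W$.

Let $b\in B$ and $s\in\Sigma$. The left ideal $\{c\in B:cb\in Bs\}$ equals $Bs'$ for some $s'\in B$. Right multiplication by $b$ embeds $B/Bs'$ in $B/Bs$. Since $W$ is injective, $\Hom_B(B/Bs',W)=0$. So $s'\in\Sigma$ and $s'b\in Bs$. Thus $\Sigma$ is a left Ore set, and
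\[
A=\{s^{-1}b:s\in\Sigma,\ b\in B\}
\]
is a subring of $Q$.

Every left ideal of $A$ is generated by its intersection with $B$, so it equals $Ab$ for some $b\in B$. The action of $B$ on $W$ extends to $A$. As an $A$-module, $W$ is still simple and divisible, and it has the same endomorphisms. This proves (4), and shows that ${}_AW$ is injective and faithful. The nonzero element $x\in A$ annihilates $1\in W$, so it is not invertible. This proves (1). Property (2) holds because finitely many elements of $Q$ have a common right denominator in $B$.

Finally, let $Ab$ be a maximal left ideal of $A$, with $b\in B$. Then $b\notin\Sigma$, so $bw=0$ for some nonzero $w\in W$. Hence $A/Ab\cong Aw=W$. So the injective module $W$ is the only simple left $A$-module, and it is therefore a cogenerator. This proves (3).
\end{proof}

\subsection{Proof of Theorem \ref{C}}

Take $A$, $Q$ and $W$ from Proposition \ref{domain}. Then $W$ is an $A$-$A$-bimodule. Let $\Lambda=A\oplus W$ be the trivial extension, with multiplication
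\[
(a,w)(a',w')=(aa',\,aw'+wa').
\]
It is finitely generated as a left $A$-module, so it is left noetherian. The ideal $W$ has square zero, and $\Lambda/W=A$ has a faithful simple module. So $W$ is the Jacobson radical of $\Lambda$.

Make $E=Q\oplus W$ into a $\Lambda$-$Q$-bimodule by
\[
(a,w)(q,v)=(aq,\,av+wq),\qquad (q,v)q'=(qq',\,vq').
\]
It contains ${}_\Lambda\Lambda=A\oplus W$ as a left submodule. Let $\pi\colon E\to W$ be the projection. Give $\Hom_A(\Lambda,W)$ its usual left $\Lambda$-structure, $(\lambda f)(\mu)=f(\mu\lambda)$. The map
\[
E\longrightarrow\Hom_A(\Lambda,W),\qquad e\longmapsto\big(\mu\mapsto\pi(\mu e)\big),
\]
is $\Lambda$-linear. It sends $(q,v)$ to the map $(a,w)\mapsto av+wq$. By Proposition \ref{domain}(4), it is bijective. Consequently $\Hom_\Lambda(-,E)\cong\Hom_A(-,W)$. By Proposition \ref{domain}(3), $E$ is an injective cogenerator for left $\Lambda$-modules.

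Every finitely generated submodule of ${}_\Lambda E$ embeds in $\Lambda$. Indeed, let $(q_1,v_1),\dots,(q_n,v_n)$ be generators, and choose $s$ as in Proposition \ref{domain}(2). Right multiplication by $s$ is an automorphism of ${}_\Lambda E$, and it carries all the generators into $\Lambda$.

Now let $M$ be a finitely generated left $\Lambda$-module, and let $0\ne m\in M$. There is a map $f\colon M\to E$ with $f(m)\ne0$. Its image is finitely generated, so it embeds in $\Lambda$. This gives a map $M\to\Lambda$ that does not annihilate $m$. Hence $M$ is torsionless.

Put $R=\Lambda^{\rm op}$. Then $R$ is right noetherian, its finitely generated right modules are torsionless, and $J^2=0$. The ring $R/J\cong A^{\rm op}$ is a domain but not a division ring. So $R$ is not semilocal, and in particular it is not QF. \qed

\end{document}
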